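# Approximately inequivalent actions of non-amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable non-amenable group has continuum many free mixing actions whose ultrapowers are pairwise non orbit equivalent. If the group is exact, then none of these actions embeds, even as a subrelation, into the ultrapower of another, so they are pairwise non weakly orbit equivalent. This solves a problem of Aaserud and Popa, for all non-amenable groups in its approximate form and for all exact groups in its strongest form.

## 1. Introduction

An infinite amenable group has a single free ergodic probability measure preserving (pmp) action up to orbit equivalence (OE), by [OW]. Every non-amenable group has continuum many. This was established in stages: two actions for groups without property (T) ([CW], [Sc]), then continuum many for property (T) groups ([H]), for free groups ([GP]), for groups containing $\mathbb F_2$ ([I]), and finally in general ([E], using [GL]). The general proof combines relative property (T) with a separability argument.

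Aaserud and Popa introduced in [AP] three coarser relations between actions,
$$\text{OE}\ \Rightarrow\ \text{app-OE}\ \Rightarrow\ \omega\text{-OE}\ \Rightarrow\ \text{weak-OE}.$$
Two actions are *$\omega$-OE* if their ultrapowers along a free ultrafilter $\omega$ have conjugate full groups. They are *approximately OE* (app-OE) if the conjugacy can be taken of ultraproduct form. They are *weakly OE* if the orbit relation of each is a class-bijective quotient of the ultrapower of the other. This last notion is the orbit analogue of the weak equivalence of Kechris ([Ke]).

In 5.7.3 of [AP] it is asked whether every non-amenable group has many non weak-OE actions, or at least many non app-OE actions. Separability arguments are not available in an ultrapower. Strong ergodicity is a weak-OE invariant, and gives two classes for non-amenable groups without property (T) (4.9 in [AP]). Uncountably many weak *conjugacy* classes were found for various groups in [AE] and [BT], but an orbit equivalence is free to change the generators on which weak conjugacy depends.

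In this paper we associate to every countable non-amenable group $\Gamma$ and every $I\subset\mathbb N$ a free mixing action $\sigma_I$ of $\Gamma$. We prove that if $J\setminus I$ is infinite, then $\sigma_I$ and $\sigma_J$ are not $\omega$-OE, for any $\omega$. If $\Gamma$ is exact, then the orbit relation of $\sigma_J$ does not even embed into the ultrapower of $\sigma_I$ (Theorem 5.1). Thus:

*Every non-amenable group has continuum many pairwise non $\omega$-OE, hence non app-OE, free mixing actions. Every exact non-amenable group has continuum many pairwise non weak-OE free mixing actions* (Corollary 5.2).

Exact groups include all countable linear groups ([GHW]) and all hyperbolic groups ([BO]), with or without property (T). The first statement is a counterpart, for the actions of one fixed group, of the existence of continuum many II$_1$ factors with non-isomorphic ultrapowers ([BCI]). It contains the theorem of [I] and [E], of which we obtain a new proof using neither relative property (T) nor [GL]. We do not settle the weak-OE problem for non-exact groups (see 5.4.3).

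The actions are distinguished by a rate. Frączyk proved in [F] that, in a Bernoulli shift of an exact group, a set of very small measure can be cut cheaply into finite pieces, at any prescribed range $r$. This quantifies a theorem of Chifan and Ioana ([CI]). We prove the same for $\sigma_I$, but how small the set must be, as a function of $r$, depends on $I$ (Theorem 4.3).

One would not expect such a rate to survive an orbit equivalence, which can distort distances arbitrarily. The main point is to arrange that it does. We build $\sigma_I$ by colouring the trees of many independent random forests, with edges drawn from long random walks and with exponentially large degrees. Under any orbit equivalence, enough of these edges are stretched only linearly (Proposition 4.4).

Several tools have earlier sources. Lemma 2.5 is a Hilbert space version of the entropy support maps of [F], which draw on [CHV]. The use of exactness in Lemma 2.4 is the argument for uniform local amenability in [BNSWW]. The path counting in Section 3 is of the kind used in [PS], and undistorted trees in non-amenable graphs appear in [BS]. Colouring the classes of a subrelation is a case of the co-induction in [E]. We include proofs of these tools in the form needed here.

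## 2. Basics on ultrapowers and thin sets

**2.1. Notations.** Throughout, $\Gamma$ is a countable non-amenable group and $\lambda$ denotes left translation on functions on $\Gamma$. By Kesten's theorem, after passing to a convolution power, we can fix a finitely supported symmetric probability measure $\nu$ on $\Gamma$ with $\|\lambda(\nu)\|_{\ell^2\to\ell^2}\le 2^{-6}$. Its convolution powers $\nu^k$ satisfy
$$\nu^k(g)\le\|\nu^k\|_2\le 2^{-6k}.\tag{2.1.1}$$

Enumerate $\Gamma\setminus\{e\}=\{g_1,g_2,\dots\}$ and give the letters $g_i^{\pm1}$ weight $i+2$. Let $|g|$ be the least total weight of a word representing $g$, and put $d(g,h)=|g^{-1}h|$. Since $\sum_g2^{-|g|}\le2$, the ball $B_r=\{g:|g|\le r\}$ has at most $2^{r+1}$ elements.

The group $\Gamma$ is *exact* if and only if for all $r,\eta>0$ there are $R$ and probability measures $p_g$ on $gB_R$, $g\in\Gamma$, with $\|p_g-p_h\|_1\le\eta$ whenever $d(g,h)\le r$ (see Chapter 5 of [BO]). We use exactness only in this form.

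If $\Gamma\curvearrowright(Y,\mu)$ is a free pmp action, we identify $\Gamma$ with the orbit of $y$ by $g\mapsto g^{-1}y$. This carries $d$ to a metric on each orbit. The *average degree* of a measurable graph on the orbits is the integral of its degree. A forest with finite components has average degree at most $2$. Hence:

(2.1.2) *If a measurable forest has degrees at most $\Delta$, and removing a set of vertices of measure at most $1/\Delta$ leaves only finite components, then its average degree is at most $4$.*

**2.2. Definition.** Let $\Gamma\curvearrowright^\sigma Y$ and $\Gamma\curvearrowright^\rho Y'$ be free pmp actions, and let $\omega$ be a free ultrafilter on $\mathbb N$. A *weak embedding* of $\rho$ into $\sigma$ consists of a trace preserving embedding $\theta:L^\infty(Y')\to L^\infty(Y)^\omega$ and a homomorphism $\beta$ from $\Gamma$ to the full group $[\sigma^\omega]$, such that $\beta_g\theta=\theta\rho_g$ for all $g$.

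The subordination $\rho\prec_{ww}\sigma$ of 4.10.2° in [AP] gives a weak embedding. In particular, weakly OE actions embed weakly into each other. An $\omega$-OE gives a weak embedding in which $\theta$ extends to an isomorphism $L^\infty(Y')^\omega\simeq L^\infty(Y)^\omega$ and $\beta_g=\theta\rho_g^\omega\theta^{-1}$.

A weak embedding can be realized on points. Take a separable $\sigma^\omega$-invariant von Neumann subalgebra $L^\infty(Z)\subset L^\infty(Y)^\omega$ containing $L^\infty(Y)$, the range of $\theta$, and the projections that describe each $\beta_g$ as an element of the full group. Then $Z$ carries two free pmp actions, $\sigma$ and $\beta$. Each $\beta$-orbit lies in a $\sigma$-orbit, and there is a factor map $(Z,\beta)\to(Y',\rho)$. We may enlarge $L^\infty(Z)$ to contain countably many further elements of the ultrapower.

**2.3. Definition.** Let $\Gamma\curvearrowright Y$ be a free pmp action and $U\subset Y$ measurable. The *$r$-components* of $U$ are the connected components of the graph joining points of $U$ that lie in the same orbit at distance at most $r$. The set $U$ is *$(r,\eta)$-thin* if it has a measurable subset $U'$ with $\mu(U\setminus U')\le\eta\mu(U)$ whose $r$-components are finite. It is thin *with bound $R$* if these components can be taken of diameter at most $R$.

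**2.4. Lemma.** *Let $\Gamma\curvearrowright Y$ be a free pmp action and $r,\eta,\delta>0$. Assume that for every $U\subset Y$ with $0<\mu(U)\le\delta$ there are a pmp extension $\tilde Y\to Y$ and an integrable map $f:\tilde U\to\ell^1(\Gamma)_+$, defined on the preimage of $U$, such that*
$$\sum_{h\in B_r}\int_{\tilde U\cap h\tilde U}\|f(y)-\lambda_hf(h^{-1}y)\|_1\,dy<\eta\int_{\tilde U}\|f(y)\|_1\,dy.\tag{2.4.1}$$
*Then every set of measure at most $\delta$ is $(r,\eta)$-thin. If $\Gamma$ is exact, this holds with a bound depending only on $r$ and $\eta$.*

*Proof.* Fix $U$ and $f$ as in the hypothesis. For $y\in\tilde Y$ put $V_y=\{g:g^{-1}y\in\tilde U\}$. This set depends only on the image of $y$ in $Y$. For a function $\varphi$ on $V_y$, let $\nabla\varphi$ be the sum of $|\varphi(g)-\varphi(g')|$ over the ordered pairs in $V_y$ with $d(g,g')\le r$.

Define $\varphi_y(g)=f(g^{-1}y)(g^{-1})$ for $g\in V_y$. By invariance of the measure, $\int\nabla\varphi_y\,dy$ is the left side of (2.4.1), and $\int\|\varphi_y\|_1\,dy=\int_{\tilde U}\|f\|_1$. So for a non-null set of $y$ there is $\varphi\in\ell^1(V_y)_+$ with $\nabla\varphi<\eta\|\varphi\|_1$.

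If $\Gamma$ is exact, take measures $p_g$ as in 2.1 for $r$ and $\eta/|B_r|$, and put $\varphi^z(g)=\varphi(g)p_g(z)$. Then
$$\sum_z\nabla\varphi^z\le\nabla\varphi+\eta\|\varphi\|_1<2\eta\sum_z\|\varphi^z\|_1 .$$
We replace $\varphi$ by a suitable $\varphi^z$, whose support has diameter at most $2R$.

In either case $\nabla\varphi<2\eta\|\varphi\|_1$. Integrating over the level sets of $\varphi$, we find a finite nonempty $F\subset V_y$ with $\nabla1_F<2\eta|F|$. Therefore
$$|(FB_r\cap V_y)\setminus F|<\eta|F|.\tag{2.4.2}$$
There are only countably many finite sets, so one $F$ works for all $y$ in a non-null set $W\subset Y$. By freeness, we may shrink $W$ so that the sets $g^{-1}W$, $g\in FB_r$, are pairwise disjoint. Then $F^{-1}W\subset U$ has finite $r$-components, of diameter at most $2R$ in the exact case. By (2.4.2), the other points of $U$ within distance $r$ of $F^{-1}W$ have measure less than $\eta\mu(F^{-1}W)$.

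Now take a maximal pair $(U',U'')$ of disjoint subsets of $U$ such that:

- the $r$-components of $U'$ are finite, of diameter at most $2R$ in the exact case;
- every point of $U$ within distance $r$ of $U'$ lies in $U'\cup U''$;
- $\mu(U'')\le\eta\mu(U')$.

If $U\setminus(U'\cup U'')$ were non-null, the preceding argument applied to it would enlarge the pair. So $U=U'\cup U''$ up to a null set. □

Now let $K$ be a countable set with an arbitrary total order, and let $\mu$ be the uniform measure on $\{\pm1\}^K$. For a non-null set $U$, write $E_U$ for expectation under the conditioned measure $\mu_U$. Define the *bias vector* $b_U:U\to[-1,1]^K$ by
$$b_U(i)=E_U[\,x_i\mid x_j,\ j<i\,].$$

**2.5. Lemma.** *Let $U$ have measure $\varepsilon>0$, and put $t=\log(1/\varepsilon)$.*

1° $\ \varepsilon t\le\int_U\|b_U\|_2^2\,d\mu\le2\varepsilon t$.

2° *If also $\mu(V)=\varepsilon$, then $\int_{U\cap V}\|b_U-b_V\|_2^2\,d\mu\le3\varepsilon$.*

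*Proof.* Let $D(a,a')$ be the relative entropy of the law on $\{\pm1\}$ with mean $a$ with respect to the law with mean $a'$. We have $D(a,a')\ge(a-a')^2/2$ by Pinsker's inequality, and $D(a,0)\le a^2$.

Let $U'\subset U$ be non-null. Consider the relative entropy of $\mu_{U'}$ with respect to $\mu_U$ on a sub-$\sigma$-algebra. It increases with the $\sigma$-algebra and is at most $\log(\mu(U)/\mu(U'))$. From $\sigma(x_j:j<i)$ to $\sigma(x_j:j\le i)$ it increases by $E_{U'}D(b_{U'}(i),b_U(i))$. Summing these increments over finite sets of indices gives
$$E_{U'}\|b_{U'}-b_U\|_2^2\le2\log\frac{\mu(U)}{\mu(U')}.\tag{2.5.1}$$

The bias vector of the whole space is $0$, so (2.5.1) gives the upper bound in 1°. For 2°, put $s=\mu(U\cap V)$, which we may assume positive, and compare both vectors with $b_{U\cap V}$. The integral is at most $8s\log(\varepsilon/s)\le8\varepsilon/e<3\varepsilon$.

For the lower bound in 1°, let $F\subset K$ be finite. By the chain rule, the relative entropy of $\mu_U$ with respect to $\mu$ on the coordinates in $F$ is $\sum_{i\in F}E_UD(a_i,0)$, where
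$$a_i=E_U[\,b_U(i)\mid x_j,\ j\in F,\ j<i\,].$$
By Jensen's inequality this sum is at most $E_U\|b_U\|_2^2$. As $F$ increases to $K$, the relative entropy tends to $t$. □

## 3. Random forests

**3.1. Definition.** Let $m\ge4$ be even. For each $g\in\Gamma$ and $h\ne e$, toss an independent coin with success probability $4^m\nu^m(h)$, which is less than $1$ by (2.1.1). Call the edge $\{g,gh\}$ *open* if the coin $(g,h)$ or the coin $(gh,h^{-1})$ succeeds. Distinct edges are independent, and $\{g,gh\}$ is open with probability between $4^m\nu^m(h)$ and $2\cdot4^m\nu^m(h)$.

A *trail* is a path $g_0,\dots,g_k$ along distinct edges. It is *short* if $d(g_0,g_k)<mk$. Delete every edge that lies on a short open trail. We call the remaining random graph $T$ an *$m$-forest*. It is an equivariant function of independent variables indexed by $\Gamma$, and its degrees are at most $\Delta_m=|\operatorname{supp}\nu^m|$.

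**3.2. Proposition.** *Let $T$ be an $m$-forest, and let $a_m(h)$ be the probability that $\{e,h\}\in T$, with $a_m(e)=0$.*

1° *$T$ is a forest, and $d\ge m\,d_T$ on each of its components, where $d_T$ is the path metric.*

2° $\ \sum_{h\in\Gamma}\big(4^m\nu^m(h)-a_m(h)\big)^+\le1$.

3° *The probability that $e$ and $g$ lie in the same component is at most $G_m(g)$, for a function $G_m\in\ell^2(\Gamma)$.*

4° *Almost surely the following holds. Let $C,C'$ be distinct components of $T$, or components of $T$ and of an independent $m'$-forest. Then $\{v\in C:vg\in C'\}$ is finite for every $g\in\Gamma$.*

*Proof.* Cycles are short trails, so $T$ is a forest. No path in $T$ is short. This proves 1°.

The expected number of open trails with $k$ edges from $e$ to $g$ is at most $(2\cdot4^m)^k\nu^{mk}(g)$. Hence the expected number of short open trails with $k$ edges starting at $e$ is at most
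$$(2\cdot4^m)^k\,2^{mk+1}\,2^{-6mk}=2\cdot2^{(1-3m)k}.$$
By translation invariance, the expected number of deleted edges at $e$ is at most $\sum_{k\ge1}4k\,2^{(1-3m)k}<1/2$. Since also $4^m\nu^m(e)\le2^{-4m}$, we get 2°.

For 3°, take $G_m=\sum_{k\ge0}(2\cdot4^m)^k\nu^{mk}$. By (2.1.1), $\|G_m\|_2\le2$.

For 4°, suppose that $v_0\in C$ and $v_0g\in C'$. By invariance it suffices to treat $v_0=e$. Each $v\in C$ with $vg\in C'$ gives open trails from $e$ to $v$ and from $g$ to $vg$. These trails depend on disjoint sets of coins. The expected number of $v$ for which such a pair of trails exists is at most
$$\sum_vG_m(v)\,G_{m'}(g^{-1}vg)\le\|G_m\|_2\|G_{m'}\|_2<\infty,$$
with $m'=m$ in the case of a single forest. □

For $C,C'$ as in 4°, the set of points of $C$ at minimal distance from $C'$ is finite and nonempty, because $d$ is proper and integer valued. We denote by $q_{C,C'}$ the uniform probability measure on this set.

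The next lemma is a canonical form of the Lipschitz extension property of trees.

**3.3. Lemma.** *To each component $C$ of an $m$-forest and each $u\in\Gamma$ one can assign, measurably and $\Gamma$-equivariantly, a probability measure $p_{C,u}$ on $C$ such that*
$$\|p_{C,u}-p_{C,u'}\|_1\le 2\,d(u,u')/m .$$

*Proof.* View $C$ as a metric tree with edges of length $1$. For a point $z$ of this tree put
$$\Phi_u(z)=\sup_{v\in C}\big(d_T(z,v)-d(u,v)/m\big),$$
the supremum being over vertices. It is finite by 3.2.1°. The function $\Phi_u$ is $1$-Lipschitz and tends to infinity at infinity, so it attains its minimum at some point $z_u$. We claim that
$$\Phi_u(z)=\Phi_u(z_u)+d_T(z,z_u)\quad\text{for all }z.\tag{3.3.1}$$

Suppose that the left side is smaller by $\varepsilon>0$ at some $z$. Move from $z_u$ towards $z$ by a small distance $s<\varepsilon$, within one edge. The terms of the supremum belonging to vertices in that direction decrease by $s$. For any other vertex $v$ we have $d_T(z,v)=d_T(z,z_u)+d_T(z_u,v)$. So its term at $z_u$ is at most $\Phi_u(z_u)-\varepsilon$, and it increases by $s$. Thus $\Phi_u$ strictly decreases, a contradiction.

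By (3.3.1), the minimizer $z_u$ is unique, and
$$2d_T(z_u,z_{u'})=(\Phi_u-\Phi_{u'})(z_{u'})+(\Phi_{u'}-\Phi_u)(z_u)\le2d(u,u')/m .$$
Let $p_{C,u}$ be the convex combination of two adjacent vertices that represents $z_u$. This identification of points of the tree with probability measures is $2$-Lipschitz. □

## 4. The actions $\sigma_I$ and their small sets

**4.1. Definition.** We choose parameters recursively, starting from $m_1=4$ and $k_0=0$. Given $m_n$, put
$$r_n=nm_n,\qquad\eta_n=1/\Delta_{m_n},\qquad t_n=\big(64|B_{r_n}|/\eta_n\big)^2 .$$
Then choose an integer $k_n$ and an even integer $m_{n+1}$ with
$$k_n\log2\ge\max(t_n,2k_{n-1}),\qquad m_{n+1}\ge16\,r_n|B_{r_n}|/\eta_n.\tag{4.1.1}$$
Both sequences are increasing.

Let $X=\{\pm1\}^{\Gamma\times\mathbb N}$ be the Bernoulli shift. Using disjoint sets of coordinates, construct independent random forests $T_{n,i}(x)$, $n,i\ge1$, as equivariant functions of $x\in X$, where $T_{n,i}$ is an $m_n$-forest. We regard components of different forests as different objects, even when they coincide as sets.

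Let $I\subset\mathbb N$. Given $x$, assign to each component of each $T_{n,i}(x)$ with $n\in I$ an independent uniform *colour* in $\{\pm1\}^{k_n}$. Let $(Y_I,\mu)$ be the probability space of pairs consisting of $x$ and these colours. Let $\sigma_I$ be the translation action of $\Gamma$ on $Y_I$.

Thus $\sigma_\emptyset$ is the Bernoulli shift, and $\sigma_J$ is a quotient of $\sigma_I$ when $J\subset I$. Each $T_{n,i}$ defines a measurable forest on the orbits of $Y_I$. For $n\in I$, the colour of the component of $e$ in $T_{n,i}$ partitions $Y_I$ into $2^{k_n}$ sets of equal measure. Every edge of this forest has both endpoints in the same set.

**4.2. Proposition.** *The action $\sigma_I$ is free, and its Koopman representation on $L^2(Y_I)\ominus\mathbb C$ is contained in a multiple of the regular representation. In particular, $\sigma_I$ is mixing and has spectral gap.*

*Proof.* Both assertions hold for $X$, so it remains to consider $L^2(Y_I)\ominus L^2(X)$. A dense subspace consists of the bounded functions $f$ with $E[f\mid x]=0$ that depend on $x$ and on the colours, in finitely many forests, at the points of a finite set $F\subset\Gamma$.

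Given $x$, the functions $f$ and $\sigma_g f$ are independent unless a component of one of these forests meets both $F$ and $gF$. By 3.2.3°, the coefficient $g\mapsto\langle\sigma_gf,f\rangle$ is therefore square summable. Hence the cyclic representation generated by $f$ embeds into the regular representation. □

**4.3. Theorem.** *Let $I\subset\mathbb N$ and $n\ge1$. A measurable set $U\subset Y_I$ is $(r_n,\eta_n)$-thin in each of the following cases:*

(a) *$n\notin I$ and $\mu(U)\le2^{-k_n}$;*

(b) *$\mu(U)\le2^{-k_{n+1}}$.*

*If $\Gamma$ is exact, then $U$ is thin with a bound depending only on $n$.*

*Proof.* We verify the hypothesis of Lemma 2.4 for $r=r_n$ and $\eta=\eta_n$. Put $\varepsilon=\mu(U)>0$ and $t=\log(1/\varepsilon)$.

Call a coloured component *early* if it belongs to some $T_{j,i}$ with $j\le n$, and *late* otherwise. An early component carries at most $k$ bits, where $k=k_{n-1}$ in case (a) and $k=k_n$ in case (b). In both cases (4.1.1) gives
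$$t\ge\max(t_n,2k).\tag{4.3.1}$$

*Step 1: weights on the bits.* Let $K(x)$ be the disjoint union of $\Gamma\times\mathbb N$ and the set of colour bits of all coloured components. By enumerating the colour bits measurably in $x$, we identify $Y_I$ with $\{\pm1\}^K$, with its uniform measure, for a fixed countable set $K$.

Let $\tilde Y\to Y_I$ be the extension obtained by giving every element of $K(x)$ an independent uniform time in $[0,1]$. Order $K(x)$ by putting $\Gamma\times\mathbb N$ before the colour bits, and ordering each of the two parts by time. Under the identification above, this is a random order on $K$ independent of the point of $Y_I$.

For each order we have the bias vector $b_U$, which we regard as a function on $\tilde U$ with values in $\ell^2(K(x))$. It does not depend on the enumeration, because $x$ is completely revealed before any colour bit. Consequently
$$b_{hU}(y)=h\cdot b_U(h^{-1}y),\qquad h\in\Gamma.$$

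Let $w_U=b_U^2$, coordinatewise. We apply Lemma 2.5 for each order and integrate. By the Cauchy–Schwarz inequality,
$$\varepsilon t\le\int_{\tilde U}\|w_U\|_1\le2\varepsilon t,\qquad
\int_{\tilde U\cap h\tilde U}\|w_U-w_{hU}\|_1\le\sqrt{3\varepsilon}\cdot2\sqrt{2\varepsilon t}\le5\varepsilon\sqrt t.\tag{4.3.2}$$

*Step 2: moving the weights to $\Gamma$.* Let $w\in\ell^1(K(x))$ with $0\le w\le1$. Write $w(C)$ for the total weight of the bits of a component $C$, and put $M=\sum_{C\text{ early}}w(C)$. For $u\in\Gamma$ define an element of $\ell^1(\Gamma)_+$ by
$$\Theta_u(w)=\sum_{(g,l)\in\Gamma\times\mathbb N}w(g,l)\,\delta_g\;+\sum_{C\text{ late}}w(C)\,p_{C,u}\;+\;\frac1M\sum_{C\ne C'\text{ early}}w(C)w(C')\,q_{C,C'}.$$
The last term is $0$ if $M=0$.

Since $w(C)\le k$ for early $C$, the last term has mass $M-M^{-1}\sum_{C\text{ early}}w(C)^2\ge M-k$. Thus
$$\|\Theta_u(w)\|_1\ge\|w\|_1-k.\tag{4.3.3}$$

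The map $v\mapsto(v\otimes v)/\|v\|_1$ is $3$-Lipschitz on the positive cone of $\ell^1$. Late components belong to $m$-forests with $m\ge m_{n+1}$. So Lemma 3.3 gives
$$\|\Theta_e(w)-\Theta_h(w')\|_1\le3\|w-w'\|_1+\frac{2|h|}{m_{n+1}}\|w\|_1.\tag{4.3.4}$$

*Step 3: conclusion.* Define $f(y)=\Theta_e(w_U(y))$ for $y\in\tilde U$. By equivariance, $\lambda_hf(h^{-1}y)=\Theta_h(w_{hU}(y))$ on $h\tilde U$. By (4.3.1), (4.3.2) and (4.3.3),
$$\int_{\tilde U}\|f\|_1\ge\varepsilon(t-k)\ge\varepsilon t/2 .$$
By (4.3.2) and (4.3.4), the left side of (2.4.1) is at most
$$|B_r|\Big(15\varepsilon\sqrt t+\frac{4r\varepsilon t}{m_{n+1}}\Big)=\frac{\varepsilon t}{2}\,|B_r|\Big(\frac{30}{\sqrt t}+\frac{8r}{m_{n+1}}\Big)\le\frac{\varepsilon t}2\Big(\frac{30}{64}+\frac12\Big)\eta .$$
This proves (2.4.1). □

For $n\in J$, the colour classes of $T_{n,i}$ in $Y_J$ have measure $2^{-k_n}$ and carry forests of large degree. We now show that this remains visible at range $r_n$ after an arbitrary change of generators.

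**4.4. Proposition.** *Let $\sigma$ and $\beta$ be free pmp actions of $\Gamma$ on $(Z,\mu)$ such that each $\beta$-orbit lies in a $\sigma$-orbit. Let $\pi:(Z,\beta)\to(Y_J,\sigma_J)$ be a factor map, and lift the forests $T_{n,i}$ to the $\beta$-orbits. Then for all sufficiently large $n$ there is $i$ such that the edges of $T_{n,i}$ whose endpoints are at $\sigma$-distance at most $r_n$ form a forest of average degree at least $14$.*

*Proof.* Write $d_\sigma$ for the metric on the $\sigma$-orbits. Choose $L$ such that
$$G=\{z:d_\sigma(z,\beta_s^{-1}z)\le L\text{ for all }s\in\operatorname{supp}\nu\}$$
has measure at least $3/4$. Let $P$ be the self-adjoint Markov operator of the $\nu$-random walk for $\beta$, and put $Q=1_GP1_G$. Then $\langle Q1_G,1_G\rangle\ge1/2$.

Let $n\ge L$ and $m=m_n$. Since $m$ is even, Jensen's inequality for the spectral measure of the vector $1_G$ gives
$$\langle Q^m1_G,1_G\rangle\ge\mu(G)^{1-m}\langle Q1_G,1_G\rangle^m\ge2^{-m}.$$
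The left side is the probability that the walk, started at a random point, stays in $G$ for $m$ steps. Such a walk ends within $\sigma$-distance $Lm\le r_n$ of its starting point. So the sets $E_h=\{z:d_\sigma(z,\beta_h^{-1}z)\le r_n\}$ satisfy
$$\sum_h\nu^m(h)\mu(E_h)\ge2^{-m}.\tag{4.4.1}$$

Let $F_{h,i}$ be the set of $z$ such that $\{e,h\}$ is an edge of $T_{n,i}$ at the point $\pi(z)$. The average degree in question is the finite sum $\sum_h\mu(E_h\cap F_{h,i})$. For fixed $h$, the sets $F_{h,i}$, $i\ge1$, are independent and have measure $a_m(h)$. Their indicators therefore converge weakly in $L^2(Z)$ to the constant $a_m(h)$. By 3.2.2° and (4.4.1),
$$\lim_{i\to\infty}\sum_h\mu(E_h\cap F_{h,i})=\sum_ha_m(h)\mu(E_h)\ge4^m2^{-m}-1\ge15 .\qquad\square$$

## 5. Non $\omega$-OE actions, non weak-OE actions and open problems

**5.1. Theorem.** *Let $\Gamma$ be a countable non-amenable group and $\omega$ a free ultrafilter on $\mathbb N$. Let $I,J\subset\mathbb N$ with $J\setminus I$ infinite.*

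1° *The actions $\sigma_I$ and $\sigma_J$ are not $\omega$-OE.*

2° *If $\Gamma$ is exact, then there is no weak embedding of $\sigma_J$ into $\sigma_I$.*

*Proof.* Suppose that $(\theta,\beta)$ is a weak embedding of $\sigma_J$ into $\sigma_I$, and realize it on a space $Z$ as in 2.2. Choose $n\in J\setminus I$ large enough for Proposition 4.4, and with $n\ge|s|$ for all $s\in\operatorname{supp}\nu$. Let $i$ be given by that proposition.

Write $\mathcal T$ for the resulting forest on $Z$. Its degrees are at most $1/\eta_n$, its average degree is at least $14$, and its edges have $\sigma$-length at most $r_n$. Each edge has both endpoints in one of the $2^{k_n}$ colour classes $U^c\subset Z$ of $T_{n,i}$.

These classes form a partition of unity in $L^\infty(Y_I)^\omega$. Represent it by a sequence of partitions $(U^c_j)_c$ of $Y_I$, $j\ge1$, into sets of measure $2^{-k_n}$. Since $n\notin I$, Theorem 4.3(a) applies to each $U_j^c$. We obtain sets $N_j\subset Y_I$ with $\mu(N_j)\le\eta_n$ such that the $r_n$-components of every $U^c_j\setminus N_j$ are finite. Enlarging $Z$, we may assume that the sequence $(N_j)_j$ defines a subset $N\subset Z$. Then $\mu(N)\le\eta_n$.

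*Proof of* 2°. If $\Gamma$ is exact, these components can be taken of diameter at most some $R$ independent of $j$. This means that
$$\mu\Big(\bigcap_{l=0}^p g_l(U_j^c\setminus N_j)\Big)=0$$
whenever $g_0=e$, $d(g_l,g_{l+1})\le r_n$ for all $l<p$, and $|g_p|>R$. These countably many conditions pass to the ultrapower. So the $r_n$-components of each $U^c\setminus N$, for the action $\sigma$ on $Z$, are finite.

Removing $N$ from $\mathcal T$ therefore leaves only finite components. By (2.1.2), the average degree of $\mathcal T$ is at most $4$, a contradiction.

*Proof of* 1°. Now $\Gamma$ is arbitrary and the embedding comes from an $\omega$-OE. Thus $\theta$ is an isomorphism of $L^\infty(Y_J)^\omega$ onto $L^\infty(Y_I)^\omega$, and $\beta=\theta\sigma_J^\omega\theta^{-1}$.

For each $j$, the $r_n$-components of the sets $U^c_j\setminus N_j$, together with the singletons in $N_j$, are the classes of a finite measurable equivalence relation on $Y_I$. Its quotient space is standard and atomless. We can therefore partition $Y_I$ into sets $P_j^a$, $1\le a\le2^{k_{n+1}}$, of equal measure, each of which is a union of classes.

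Let $(P^a)_a$ be the resulting partition in the ultrapower, and enlarge $Z$ to contain it. For $g\in B_{r_n}$ and $a\ne a'$, the sets $(U_j^c\setminus N_j)\cap P^a_j$ and $g\big((U_j^c\setminus N_j)\cap P_j^{a'}\big)$ are disjoint. The same then holds in the ultrapower. So every edge of $\mathcal T$ that avoids $N$ has both endpoints in the same set $P^a$. The edges meeting $N$ contribute at most $2$ to the average degree.

Let $F_h\subset Y_J$ be the event that $\{e,h\}\in T_{n,i}$. Identifying sets with projections, and writing $\tau$ for the trace, we have shown that
$$\sum_{h,a}\tau\big(\theta(F_h)\,P^a\,\beta_h(P^a)\big)\ge12 .$$
This is a finite sum. Apply $\theta^{-1}$, and represent $(\theta^{-1}(P^a))_a$ by a sequence of partitions of $Y_J$ into sets of equal measure. One of these partitions, say $(Q^a)_a$, satisfies
$$\sum_{h,a}\mu(F_h\cap Q^a\cap hQ^a)>11 .$$
In other words, the edges of $T_{n,i}$ in $Y_J$ having both endpoints in the same set $Q^a$ form a forest of average degree greater than $11$.

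By the choice of $n$, these edges have length at most $nm_n=r_n$. Each $Q^a$ has measure $2^{-k_{n+1}}$, so it is $(r_n,\eta_n)$-thin by Theorem 4.3(b), applied to $Y_J$. By (2.1.2), the average degree is at most $4$, again a contradiction. □

**5.2. Corollary.** *Every countable non-amenable group $\Gamma$ has continuum many free mixing pmp actions with spectral gap that are pairwise non $\omega$-OE for every $\omega$, and thus pairwise non app-OE. If $\Gamma$ is exact, then these actions are pairwise non weak-OE, and none of them is $\prec_{ww}$-subordinate to another.*

*Proof.* Take a family of continuum many infinite subsets of $\mathbb N$ with pairwise finite intersections. Apply Proposition 4.2 and Theorem 5.1 to the corresponding actions. □

**5.3. Corollary.** *If $\Gamma$ is a non-elementary hyperbolic group and $J\setminus I$ is infinite, then the* II$_1$ *factors $L^\infty(Y_I)^\omega\rtimes\Gamma$ and $L^\infty(Y_J)^\omega\rtimes\Gamma$ are not isomorphic.*

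*Proof.* Let $\theta$ be an isomorphism from the second factor onto the first. By alternately adjoining the Fourier coefficients of images under $\theta$ and $\theta^{-1}$, we find separable $\Gamma$-invariant subalgebras
$$L^\infty(Y_I)\subset D_I\subset L^\infty(Y_I)^\omega,\qquad L^\infty(Y_J)\subset D_J\subset L^\infty(Y_J)^\omega$$
with $\theta(D_J\rtimes\Gamma)=D_I\rtimes\Gamma$. The actions on $D_I$ and $D_J$ are free, and they are ergodic by spectral gap.

By [PV], the crossed product of a free ergodic pmp action of a non-elementary hyperbolic group has a unique Cartan subalgebra up to unitary conjugacy. So we may assume that $\theta(D_J)=D_I$. By freeness, the relative commutants of $D_I$ and $D_J$ in the two original factors are $L^\infty(Y_I)^\omega$ and $L^\infty(Y_J)^\omega$. Thus $\theta$ is an $\omega$-OE, contradicting 5.1.1°. □

**5.4. Final remarks.**

*5.4.1. Classical orbit equivalence.* Since OE implies $\omega$-OE, Corollary 5.2 recovers the theorem of [I] and [E]. The argument also gives an explicit sufficient condition for two members of the family to be non-OE, namely that $I\triangle J$ be infinite. A separability argument shows only that each OE class meets a given family in a countable set.

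*5.4.2. Small sets and weak containment.* Let $\Gamma$ be exact. Since $r_n\to\infty$ and $\eta_n\to0$, Theorem 4.3(b) shows that every $\sigma_I$ has the approximate hyperfiniteness property of small sets proved in [F] for Bernoulli shifts. For infinite $I$, however, $\sigma_I$ is not weakly contained in the Bernoulli shift $\sigma_\emptyset$, by 5.1.2°. So this property does not characterize the actions weakly contained in a Bernoulli shift, for any exact non-amenable group.

*5.4.3. Non-exact groups.* Exactness is used only to bound the diameters of the components in Lemma 2.4. Such a bound can fail for non-exact groups, already for Bernoulli shifts, by an example of Hutchcroft recorded in [F]. Part 1° of Theorem 5.1 avoids the difficulty by returning to $Y_J$ through $\theta^{-1}$, which is not available for a weak embedding. We do not know whether every non-exact group has continuum many non weak-OE free ergodic actions. In particular, the question in [AP] of whether every property (T) group has two such actions is answered here only for exact groups.
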